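\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\K}{{\mathscr K}}
\newcommand{\M}{{\mathscr M}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\V}{{\mathscr V}}
\newcommand{\Vt}{\widetilde{\mathscr V}}
\newcommand{\St}{\widetilde{S}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Ot}{\Omega^{\rm top}_{\R}}
\newcommand{\Oh}{\Omega^{\rm h}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\Pol}{{\rm Pol}}
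\newcommand{\Hdg}{{\rm Hdg}}
\newcommand{\MHM}{{\rm MHM}}
\newcommand{\st}{{\rm st}}
\newcommand{\rk}{{\rm rk}\,}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}{Corollary}
\newtheorem{iprop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{iques}{Question}

\begin{document}
\title[Integral cobordism classes of Hodge modules]{Integral cobordism classes of Hodge modules and singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the self-dual complex underlying a polarized Hodge module on a compact complex algebraic variety $X$, for instance the intersection complex, is topologically cobordant to an integral combination of smooth projective varieties over $X$. The equality holds in the $L$-homology of $X$ with no prime inverted, and the varieties can be chosen so as to give the motivic Chern class of the Hodge module as well. This is an integral form of the Hodge index theorem for singular varieties, whose image in rational homology is the Brasselet--Sch\"urmann--Yokura formula recently proved by Tan. It implies that four times an irreducible compact variety is Witt bordant, over the variety itself, to a combination of smooth varieties, where the factor four is optimal. The main step is a logarithmic Atiyah--Meyer formula in $L$-homology.
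\end{abstract}
\maketitle

\section*{Introduction}
The $L$-class of a compact complex algebraic variety $X$ was defined in \cite{GM}. It depends only on the cobordism class of the intersection complex, and extends to a transformation $L_*$ on the cobordism group $\Om_{\R}(X)$ of algebraically constructible self-dual $\R$-complexes, see \cite{CS}, \cite{BSY}. By \cite{BSY} and \cite{FPS1} there are transformations commuting with direct images
\begin{equation}
K_0({\rm Var}/X)\xrightarrow{\ \Hdg\ }K_0\bigl(\MHM(X,\R)\bigr)\xrightarrow{\ \Pol\ }\Om_{\R}(X)\xrightarrow{\ L_*\ }H_{2\bullet}(X,\Q).
\label{1}
\end{equation}
Here $\Pol$ sends a pure Hodge module of weight $w$ to its underlying complex endowed with a polarization multiplied by $(-1)^{w(w+1)/2}$, and $\Pol\circ\Hdg$ is denoted by $sd$. Hodge modules are understood as in \cite{Sa1}, \cite{Sa2}, so that local monodromies are quasi-unipotent.

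The Hodge filtration gives on the other hand the {\it motivic Chern class}
\[
\DR_y[\M]:=\sum_{j,p}(-1)^j\,[{\mathscr H}^j\Gr_F^p\DR(\M)]\,(-y)^p\in K_0(X)[y,y^{-1}],
\]
from which the Hirzebruch class $T_{y*}(\M)$ is obtained by a normalized Todd class transformation. The transformations $T_{1*}$ and $L_*\circ\Pol$ agree on the image of $\Hdg$. Their agreement on intersection complexes was conjectured in \cite{BSY}. It was shown for $\Q$-homology manifolds in \cite{FP}, \cite{FPS1}, for several other classes of varieties in \cite{AMS}, and recently for all mixed Hodge modules by Tan \cite{Ta}.

The simplest explanation of this formula would be that the intersection complex is equivalent to a combination of smooth varieties. Fern\'andez de Bobadilla, Pallar\'es and Saito raised this problem in \cite[Section 10]{FPS2}, and pointed out the difficulty caused by the direct factors in the decomposition theorem. We study it in the cobordism group which is used in the topology of singular spaces.

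Let $\Ot(X)$ be the group defined in the same way as $\Om_{\R}(X)$, but with {\it semialgebraically\/} constructible complexes. This is a generalized homology group. By \cite{Ra}, \cite{Wo} we have
\[
\Ot(X)=H_0\bigl(X,\LL(\R)\bigr)\oplus H_2\bigl(X,\LL(\R)\bigr),
\]
with $\LL(\R)$ the $4$-periodic $L$-theory spectrum of $\R$, and the class of the intersection complex is the $L$-theory fundamental class of $X$. The transformation $L_*$ factors through $\Ot(X)$, and forgets its torsion. This torsion can be large, since the localization of $\Ot(X)$ at $2$ is isomorphic to $H_{2\bullet}(X,\Z_{(2)})$, see \cite{TW}. We keep the notation $\Pol$ and $sd$ for the transformations with values in $\Ot(X)$.

\begin{iques}\label{Q1}
Is the class of the intersection complex in $\Ot(X)$ an integral combination of classes of smooth projective varieties over $X$?
\end{iques}

The answer is affirmative for every Hodge module, and the same varieties compute the motivic Chern class.

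\begin{ithm}\label{T1}
Let $X$ be a compact complex algebraic variety, and $\mu\in K_0(\MHM(X,\R))$. There are finitely many morphisms $g_a:Y_a\to X$, with $Y_a$ connected, smooth and projective of dimension at most $\dim X$, and Laurent polynomials $c_a\in\Z[y,y^{-1}]$, such that
\begin{equation}
\begin{aligned}
\Pol(\mu)&=\sum_a c_a(1)\,sd[Y_a\to X]&&\text{in }\ \Ot(X),\\
\DR_y(\mu)&=\sum_a c_a(y)\,(g_a)_*\DR_y[Y_a]&&\text{in }\ K_0(X)[y,y^{-1}].
\end{aligned}
\label{2}
\end{equation}
\end{ithm}

Applying $L_*$ to the first line and the Todd class transformation to the second, we recover the equality $L_*\circ\Pol=T_{1*}$ of \cite{Ta}, which is not used in this paper.

For an irreducible closed subvariety $Z\subset X$, put $[Z]_{\IC}:=\Pol\bigl[\IC_Z\R_h[-\dim Z]\bigr]$. This is the class of the intersection complex with its natural pairing, up to a sign depending only on $\dim Z$. Choose for each $Z$ a desingularization $\widetilde Z\to Z$ which is an isomorphism over the smooth locus.

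\begin{icor}\label{C1}
The transformations $\Pol$ and $sd$ have the same image in $\Ot(X)$. This subgroup is generated by the classes $[Z]_{\IC}$, and also by the classes $sd[\widetilde Z\to X]$, where $Z$ runs over the irreducible closed subvarieties of $X$.
\end{icor}

In particular $g_*[V]_{\IC}=\sum_Zm_Z[Z]_{\IC}$ with $m_Z\in\Z$, for any morphism $g:V\to X$ from an irreducible compact variety. Cappell and Shaneson \cite{CS} obtain a formula of this shape when the strata are simply connected. Here there is no condition on the monodromy, but the $Z$ need not be closures of strata.

We get also a statement about the variety itself, in Siegel's bordism group of Witt spaces \cite{Si}.

\begin{icor}\label{C2}
Let $X$ be an irreducible compact variety of dimension $d$. There are irreducible subvarieties $Z_a\subset{\rm Sing}\,X$, of even codimension $k_a$ in $X$, and integers $m_a$ such that
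\begin{equation}
[X]_{\IC}=sd[\widetilde X\to X]+\sum_a m_a\,sd[\widetilde Z_a\to X]\quad\text{in }\ \Ot(X),
\label{3}
\end{equation}
\begin{equation}
4\,[X]=4\,[\widetilde X]+\sum_a4\,m_a\,[\widetilde Z_a\times\PP^{k_a}]\quad\text{in }\ \Om^{\rm Witt}_{2d}(X).
\label{4}
\end{equation}
The factor $4$ cannot be replaced by a smaller positive integer, even for $d=2$.
\end{icor}

These assertions come from an explicit formula. The group $\Ot(X)$ is a module over the topological $K$-group $KU^0(X)$, see Section~\ref{S2}. Let $Y$ be a smooth projective variety, $D\subset Y$ a simple normal crossing divisor, and $j:U\hookrightarrow Y$ its complement. For a polarizable variation of $\R$-Hodge structure $\V$ on $U$ with quasi-unipotent local monodromies, let $\Vt$ be the Deligne extension whose residues have eigenvalues in $(-1,0]$. We regard $\V$ as a complex of Hodge modules whose underlying sheaf is placed in degree $0$.

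\begin{ithm}\label{T2}
In the above notation we have
\begin{equation}
\Pol[j_!\V]=\Bigl(\sum_p(-1)^p\,[\Gr_F^p\Vt]\Bigr)\cdot sd[U\hookrightarrow Y]\quad\text{in }\ \Ot(Y).
\label{5}
\end{equation}
\end{ithm}

For $D=\emptyset$ this refines the twisted signature formula of Atiyah \cite{At} and Meyer \cite{Me}. The corresponding formula for $\DR_y$ is known, see \cite{CLMS}, \cite{Sch}. The direct images of the classes $[j_!\V]$ generate the Grothendieck group of Hodge modules, so \eqref{5} determines $\Pol$ with values in $\Ot$ completely.

Another refinement of the rational formula, in $K$-homology, is conjectured in \cite{Al}. It does not give the above results at the prime $2$, since the signature operator of a $2n$-manifold corresponds only to $2^n$ times its $L$-theory class, see \cite{LNS}. The following shows that information is really lost. As in \cite{FPS2}, $\IC'_X$ is the direct sum of the $\IC_{X_i}\R_h[-\dim X_i]$ over the irreducible components $X_i$ of $X$.

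\begin{iprop}\label{P1}
There is a projective variety $X$ such that $\R_{h,X}$ and $\IC'_X$ have the same $L$-class and the same class $\DR_1$ in $K_0(X)$, but different classes in $\Ot(X)$.
\end{iprop}

For the proof of Theorem~\ref{T2} we cannot divide by the degree of a covering, nor test classes on framed submanifolds, as one can in rational homology. Instead we show that a continuous family of {\it germs\/} of self-dual complexes, one at each point of $Y$, has a class in $\Ot(Y)$. In such a family the local monodromies can be deformed, even if the global local system is rigid. If $1$ is not one of their eigenvalues, we deform all of them to $-1$, and the coefficients then split off as a vector bundle. The general case is reduced to this one by a small unitary twist. The effect of the twist is a Betti version of results of Beilinson--Bernstein \cite{BB} and Davis--Vilonen \cite{DV} on Jantzen filtrations.

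The cobordisms obtained in this way are not algebraically constructible. We make no assertion about the image of $sd$ in $\Om_{\R}(X)$ itself, or about the image of $\Hdg$.

\tableofcontents
\numberwithin{equation}{section}

\section{Topological cobordism groups}\label{S1}
We use the Witt groups of triangulated categories with duality \cite{Ba}. The group $\Om_{\R}(X)$ is the direct sum of the symmetric and skew-symmetric Witt groups of algebraically constructible complexes, see \cite{BSY}, \cite{SW}. For a compact semialgebraic set $X$, we define $\Ot(X)$ in the same way with semialgebraically constructible $\R$-complexes. Let $\Oh(X)$ be the Witt group of semialgebraically constructible $\C$-complexes endowed with perfect {\it Hermitian\/} pairings. These groups are covariant for continuous semialgebraic maps, and semialgebraically homotopic maps induce the same morphism.

Let $K$ be a semialgebraic triangulation of $X$. Simplices are closed, and $\st(\si)$ denotes the open star of $\si$. A $K$-constructible sheaf is the same as a {\it cellular sheaf}, that is, a system of finite-dimensional vector spaces $\F_\si$ with transitive maps $\F_\si\to\F_\tau$ for $\si\subset\tau$. The bounded derived category of cellular sheaves is equivalent to the category of $K$-constructible complexes, see \cite[Section 8.1]{KS}. Denote the corresponding Witt groups by $\Ot(K)$ and $\Oh(K)$. By \cite{Wo}, the shifted Witt groups of $K$ with coefficients in $A=\Q$ or $\R$ are the homology groups $H_\bullet(K,\LL(A))$.

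If $\tau$ is a maximal simplex, the localization theorem \cite{Ba} gives a long exact sequence relating the shifted Witt groups of $K\setminus\{\tau\}$, of $K$, and of a point. By {\it d\'evissage\/} we mean induction on the number of simplices, using this sequence and the five lemma.

Fix $\eta\in\{i,-i\}$. A real pairing $S$ is extended sesquilinearly to the complexification. Define $\iota_\eta:\Ot(X)\to\Oh(X)$ by sending $(\F,S)$ to $(\F_\C,S)$ if $S$ is symmetric, and to $(\F_\C,-\eta S)$ if $S$ is skew-symmetric.

\begin{lem}\label{L1.1}
The morphisms $\Ot(K)\to\Ot(X)$, $\Oh(K)\to\Oh(X)$ and $\iota_\eta$ are bijective.
\end{lem}

\begin{proof}
The groups of $X$ are the inductive limits of those of the triangulations $K'$ refining $K$. Let $g:K'\to K$ be a simplicial approximation of the identity. It is a homotopy equivalence, so $g_*:\Ot(K')\to\Ot(K)$ is bijective. Its composition with $\Ot(K)\to\Ot(K')$ is bijective by d\'evissage, since $g$ maps each simplex of $K$ to itself with degree $1$. This gives the first assertion.

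The shifted Witt groups of $\R$ are $\Z$ in degrees divisible by $4$, the Hermitian ones of $\C$ are $\Z$ in even degrees, and the others vanish. So $\iota_\eta$ is bijective for a point in every degree, hence for $K$ by d\'evissage. The remaining assertions follow.
\end{proof}

We identify $\Ot(X)$ with $\Oh(X)$ by $\iota_\eta$. The value of $\eta$ will be fixed in Section~\ref{S5}.

Tate twists of $\R$-complexes are trivialized by $2\pi i$. A polarization $S$ of a Hodge module $\M$ of weight $w$ is $(-1)^w$-symmetric. If $\F$ is the underlying $\C$-complex, we thus have
\begin{equation}
\Pol[\M]=[\F,\eta^wS]\quad\text{in }\ \Oh(X).
\label{1.1}
\end{equation}
We will use the following facts from \cite[Theorem 3]{FPS1}: this class is independent of $S$, the transformation $\Pol$ commutes with direct images, and on a point it is the Hodge signature $\sum_p(-1)^p\dim\Gr_F^p$. Note that $\Pol[\M(1)]=-\Pol[\M]$.

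\section{Continuous families of cellular sheaves}\label{S2}
The following construction is a variant, with varying coefficient rings, of the one in \cite{Ra}, \cite{Wo}.

A {\it parameter system\/} $\Pi$ on $K$ consists of compact contractible spaces $\Pi_\si$ with transitive continuous maps $\Pi_\si\to\Pi_\tau$ for $\si\subset\tau$. A {\it family\/} $\F$ on $(K,\Pi)$ consists of complex vector bundles $\F_\si$ on $\Pi_\si$ with transitive morphisms $\F_\si\to\F_\tau|_{\Pi_\si}$. Each point $x\in\Pi_\si$ determines a cellular sheaf on $\st(\si)$, called the {\it fiber\/} of $\F$ at $x$. The families form an exact category, where exactness is checked on the fibers. Let $D(K,\Pi)$ be its bounded derived category. If all the $\Pi_\si$ are points, we get the usual cellular sheaves.

For a vector bundle $E$ on $\Pi_\tau$, let $I_\tau(E)$ be the family which is $E|_{\Pi_\si}$ for $\si\subset\tau$, and $0$ otherwise. We have
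\begin{equation}
{\rm Hom}\bigl(\F,I_\tau(E)\bigr)={\rm Hom}(\F_\tau,E),
\label{2.1}
\end{equation}
so $I_\tau(E)$ is injective. The morphism $\F\to\bigoplus_\tau I_\tau(\F_\tau)$ is split injective at each simplex, and its cokernel vanishes on the maximal simplices of the support of $\F$. Hence every family has a finite resolution by sums of the $I_\tau(E)$.

Orient the simplices, and put
\[
\omega:=\bigoplus_\tau I_\tau(\C)[\dim\tau],\qquad\DD\F:=\bigoplus_\tau I_\tau\bigl(\,\overline{\F}{}_\tau^{\,*}\bigr)[\dim\tau],
\]
with differentials given by the simplicial boundary and the transposes of the structure morphisms. By \eqref{2.1}, morphisms $\F'\to\DD\F$ are the same as pairings $\F'\otimes\overline{\F}\to\omega$. We thus get a canonical morphism $\F\to\DD\DD\F$. On each fiber $\DD$ is the conjugate of the Verdier dual, so this morphism is a quasi-isomorphism. Therefore $D(K,\Pi)$ is a triangulated category with duality, and a pairing is perfect if and only if it is perfect on every fiber. Let $\Oh(K,\Pi)$ be its Witt group.

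\begin{lem}\label{L2.1}
The morphism $\Oh(K)\to\Oh(K,\Pi)$ given by constant families is bijective.
\end{lem}

\begin{proof}
Let $\tau$ be a maximal simplex, and $K':=K\setminus\{\tau\}$. The functor $\F\mapsto\F_\tau$ to the bounded derived category of vector bundles on $\Pi_\tau$ has the fully faithful right adjoint $I_\tau$. It is thus a localization, and it transforms $\DD$ into the Hermitian dual shifted by $\dim\tau$. Its kernel is equivalent to $D(K',\Pi)$. Indeed, the latter category embeds fully faithfully by the above resolutions, and $\F\to\F|_{K'}$ is a quasi-isomorphism when $\F_\tau$ is acyclic.

By d\'evissage it remains to show that the inclusion of $\C$ in the algebra $C(\Pi_\tau)$ of continuous functions induces bijections of the shifted Hermitian Witt groups, that is, of the projective $L$-groups. The projective $L$-groups of a unital complex $C^*$-algebra are naturally isomorphic to its topological $K$-groups. (This is due to Karoubi, Miller and Rosenberg, see \cite{LN}.) Since $\Pi_\tau$ is contractible, the lemma follows.
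\end{proof}

By Lemmas~\ref{L1.1} and \ref{L2.1}, every self-dual complex of families has a class in $\Oh(X)$. This class is unchanged by pullback under a morphism of parameter systems, since pullback preserves constant families. In particular:
\begin{equation}
\begin{gathered}
\text{a self-dual complex of families with parameters $\Pi_\si\times[0,1]$}\\
\text{has the same class at $t=0$ and at $t=1$.}
\end{gathered}
\label{2.2}
\end{equation}

Take now $\Pi_\si=\si$. For a vector bundle $E$ on $X$ with a positive Hermitian metric, set $(E\otimes\F)_\si:=E|_\si\otimes\F_\si$. This makes $\Oh(X)$ a module over $KU^0(X)$. If $E$ has a non-degenerate Hermitian form of any signature, it is an orthogonal sum of a positive subbundle $E^+$ and a negative subbundle $E^-$. The tensor product with $E$ is then the multiplication by $[E^+]-[E^-]$.

\begin{lem}\label{L2.2}
This module structure is independent of $K$. For a continuous semialgebraic map $g:X'\to X$, we have
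\[
g_*(g^*\xi\cdot u)=\xi\cdot g_*u\qquad\bigl(\xi\in KU^0(X),\ u\in\Oh(X')\bigr).
\]
\end{lem}

\begin{proof}
Assume first that $g:K'\to K$ is simplicial, and give $K'$ the parameter system $\Pi'_{\si'}:=g(\si')$. The rule $I_{\tau'}(E)\mapsto I_{g(\tau')}(E)$ defines a functor $D(K',\Pi')\to D(K,\Pi)$, which is the usual direct image on each fiber. Pairings are pushed forward by using the map of simplicial chains $g_*\omega\to\omega$, and perfect pairings remain perfect by Verdier duality on the fibers. This functor extends the direct image of constant families, and commutes with the tensor product by bundles on $X$. Pulling back by the maps $\si'\to g(\si')$, we get the formula.

The general case follows by simplicial approximation. The independence of $K$ is obtained by taking a simplicial approximation of the identity.
\end{proof}

\section{Hermitian local systems}\label{S3}
Let $Y$ be a connected smooth projective variety of dimension $n$, and $D=\bigcup_kD_k$ a simple normal crossing divisor with complement $j:U\hookrightarrow Y$. Fix small tubular neighborhoods $B_k$ of the $D_k$. Choose continuous functions $\rho_k:Y\to[0,1]$, equal to $1$ outside a compact subset of $B_k$, such that $\rho_k/|z_k|$ is continuous and positive for any local equation $z_k$ of $D_k$.

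Let $\V$ be a complex local system on $U$ with a non-degenerate Hermitian form $S$. The monodromy around $D_k$ is an automorphism $T_k$ of $\V|_{B_k\cap U}$, and these commute wherever they are simultaneously defined. Assume their eigenvalues have absolute value $1$, and write
\[
T_k=\exp(2\pi iA_k),\quad\text{with the eigenvalues of $A_k$ in }[0,1).
\]
The $A_k$ are self-adjoint for $S$, since the $T_k$ are isometries. We use multi-index notation, such as $\rho^A=\prod_k\rho_k^{A_k}$. The Deligne extension $\Vt$ is locally freely generated by the sections $z^{-A}v$, where $v$ runs over a basis of the multivalued horizontal sections. The form
\[
\St(u,v):=S(\rho^Au,\rho^Av)
\]
extends to a continuous non-degenerate Hermitian form on $\Vt$, because $(z/|z|)^{A}$ is an isometry. Decomposing $(\Vt,\St)$ as in Section~\ref{S2}, we put
\[
\xi(\V,S):=[\Vt^+]-[\Vt^-]\in KU^0(Y).
\]

\begin{prop}\label{P3.1}
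Fix a perfect Hermitian pairing $q$ on $\C_Y[n]$. There is $\kappa\in\Oh(Y)$ such that
\begin{equation}
\bigl[j_!\V[n],\,S\otimes q\bigr]=\xi(\V,S)\cdot\kappa
\label{3.1}
\end{equation}
for every $(\V,S)$ as above for which no $T_k$ has the eigenvalue $1$.
\end{prop}

\begin{proof}
Take a finite open covering $\{O_\la\}$ of $Y$ such that $O_\la\subset B_k$ whenever $O_\la$ meets $D_k$, and such that $D_k$ has an equation $z_{k,\la}$ on $O_\la$. Put $z_{k,\la}=1$ if $O_\la\cap D_k=\emptyset$. Let $\{\chi_\la\}$ be a subordinate partition of unity. Choose a triangulation $K$ for which $D$ is a subcomplex, and so fine that every simplex meeting ${\rm Supp}\,\chi_\la$ is contained in $O_\la$. For $x\in Y$, let $\st(x)$ be the open star of the smallest simplex containing $x$, and set
\[
\theta_k^x:=\sum_\la\chi_\la(x)\,d\arg z_{k,\la}.
\]
Here $x$ is a parameter, so $\theta^x_k$ is a {\it closed\/} real one-form on $\st(x)\cap U$. Its period is $2\pi$ around $D_k$, and $0$ around the other components, wherever these meet $\st(x)$.

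Let $\nabla$ be the flat connection of $\V$. For $t\in[0,1]$, consider on $\st(x)\cap U$ the connection
\[
\nabla^{x,t}:=\nabla+it\sum_k\bigl(A_k-\tfrac12\bigr)\theta_k^x.
\]
It is flat, since the $A_k$ are horizontal and commute. It preserves $S$, since they are self-adjoint. Its monodromy around $D_k$ is $\exp 2\pi i\bigl((1-t)A_k+t/2\bigr)$, which does not have the eigenvalue $1$.

We define a family $\F$ with parameters $\si\times[0,1]$. If $\si\subset D$, put $\F_\si=0$. Otherwise $\st(\si)$ is a contractible subset of $U$, and the fiber of $\F_\si$ at $(x,t)$ is the space of $\nabla^{x,t}$-horizontal sections on $\st(\si)$. The structure morphisms are the restrictions. Representing $q$ by a multiple of the fundamental cycle, we get a Hermitian pairing $S\otimes q$ on $\F[n]$. Each fiber of $\F$ is the extension by zero of a local system, and coincides with its derived direct image by the above property of the monodromies. So the pairing is perfect.

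At $t=0$ we have the constant family $j_!\V$. At $t=1$ we have
\[
\nabla^{x,1}=\Bigl(\nabla+i\sum_kA_k\theta_k^x\Bigr)\otimes\Bigl(d-\frac i2\sum_k\theta_k^x\Bigr).
\]
The second factor defines, in the same way, a self-dual family $\F^0[n]$ with parameters $\si$, which is independent of $\V$. Let $\kappa$ be its class.

The first factor has trivial local monodromies. It therefore extends to a local system on $\st(x)$, which is constant since $\st(x)$ is contractible. Its horizontal sections are
\[
u=\exp\Bigl(-i\sum_{k,\la}\chi_\la(x)\arg z_{k,\la}\cdot A_k\Bigr)v,\qquad\nabla v=0.
\]
The section $\rho^{-A}u$ extends to a continuous section of $\Vt$ on $\st(x)$. Evaluating it at the point $x$, we get an isometry from the space of horizontal sections onto $(\Vt_x,\St)$. This isometry depends continuously on $x$ in each simplex, since the $z_{k,\la}/z_{k,\la'}$ are units. Hence $\F|_{t=1}$ is isometric to $(\Vt,\St)\otimes\F^0$, and \eqref{3.1} follows from \eqref{2.2}.
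\end{proof}

\section{Hodge bundles along the boundary}\label{S4}
We say that a Hermitian form $S$ {\it polarizes\/} a flag $F$ if there is an $S$-orthogonal decomposition $\bigoplus_pV^p$ with $F^p=\bigoplus_{p'\geq p}V^{p'}$, such that $(-1)^pS$ is positive on $V^p$.

\begin{prop}\label{P4.1}
In the notation of Section~{\rm\ref{S3}}, assume that $\V$ underlies a polarized variation of $\R$-Hodge structure with quasi-unipotent local monodromies. Let $S$ be the multiple of the polarization which polarizes the Hodge filtration $F$ in the above sense. Then $F$ extends to a filtration of $\Vt$ by subbundles, and
\[
\xi(\V,S)=\sum_p(-1)^p\,[\Gr_F^p\Vt]\quad\text{in }\ KU^0(Y).
\]
\end{prop}

\begin{proof}
The flag $\rho^{-A}F$ on $U$ is polarized by $\St$, but it degenerates along $D$. We remedy this by truncating $\rho$. (A truncation of this kind is also used in \cite[Section 4.4]{Ta}.) Let $A_k=a_k+\nu_k$ be the Jordan decomposition, with $\nu_k$ nilpotent. Both parts are self-adjoint. For $s\in[0,1]$ and $\ep>0$, put
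\[
F_{s,\ep}:=\max(\rho,s)^{-a}\max(\rho,\ep)^{-\nu}F\quad\text{on }\ U.
\]
We will show the following.
\begin{itemize}
\item[(a)] For each $\ep$, these flags extend continuously to $Y\times[0,1]$.
\item[(b)] For small $\ep$, the flag $F_{0,\ep}$ is polarized by $\St$ at every point of $Y$.
\end{itemize}
These imply the proposition, since $F_{1,\ep}$ is the image of $F$ under a continuous automorphism of $\Vt$.

Both assertions are local by the compactness of $Y$. Take coordinates $z$ centered at a point of $Y$, with $D=\{z_1\cdots z_l=0\}$. The components of $D$ not passing through this point can be ignored. Indeed, their factors are continuous automorphisms in (a), and cancel the corresponding factors of $\St$ in (b) when $\ep$ is small.

Let $V$ be the space of multivalued horizontal sections, and $\Phi(z)$ the period map. Choose $m$ with all the $T_k^m$ unipotent, and put $z_k=w_k^m$ for $k\leq l$, and $z_k=w_k$ for $k>l$. By the nilpotent orbit theorem \cite{Scm}, $\Psi(w):=z^\nu\Phi(z)$ extends holomorphically over $w=0$. In the frame $z^{-A}v$ of $\Vt$, the Hodge filtration is $w^{ma}\Psi(w)$. It is a function of $z$, so
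\[
\Psi(\zeta w)=\zeta^{-ma}\Psi(w)\qquad(\zeta\in\mu_m^l).
\]
The eigenvalues of $ma_k$ belong to $\{0,\dots,m-1\}$. It follows that $\Psi(0)$ is stable by the $a_k$.

Write $\Psi(w)=g(w)\Psi(0)$, with $g$ holomorphic and $g(0)=1$. Averaging over $\mu_m^l$, we may assume $g(\zeta w)=\zeta^{-ma}g(w)\zeta^{ma}$. Let $g_{bb'}$ be the block of $g$ which maps the joint eigenspace of the $ma_k$ with eigenvalues $b'$ to the one with eigenvalues $b$. The exponents of $w_k$ in $g_{bb'}$ are congruent to $b'_k-b_k$ modulo $m$. Hence $G:=w^{ma}g\,w^{-ma}$ is holomorphic in $z$, and
\begin{equation}
G_{bb'}\ \text{ is divisible by }\ \prod_{b_k>b'_k}z_k.
\label{4.1}
\end{equation}
Since $\det G=\det g$, the filtration $F=G\Psi(0)$ extends by subbundles. Moreover $\max(\rho,s)^{-a}F$ is the image of $\Psi(0)$ under the matrix with blocks
\[
G_{bb'}\prod_k\max(\rho_k,s)^{(b'_k-b_k)/m}.
\]
The exponents are greater than $-1$, so this matrix is continuous in $(z,s)$ by \eqref{4.1}. Its determinant is $\det G$. This proves (a).

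For (b), let ${\mathscr D}$ be the open set of flags in $V$ polarized by $S$. Put $h_k:=\rho_k/|z_k|$ and $t_k:=\max(|z_k|,\ep/h_k)$. In the above frame we have $\St(u,v)=S(h^Au,h^Av)$, and
\[
h^AF_{0,\ep}=(z/|z|)^a\,t^{-\nu}\Psi(w).
\]
By continuity this holds also on $D$, for any choice of the arguments of the vanishing coordinates. The factor $(z/|z|)^a$ is an isometry. So we have to show $t^{-\nu}\Psi(w)\in{\mathscr D}$ for all $w$ in a neighborhood of $0$ independent of $\ep$.

Let $w'$ be obtained from $w$ by replacing $|w_k|$ with $t_k^{1/m}$ for $k\leq l$. Then $|w-w'|=O(\ep^{1/m})$, and $t_k\geq c\,\ep$ for some $c>0$. The flag $F':=t^{-\nu}\Psi(w')$ is a value of the period map up to a bounded isometry, so $F'\in{\mathscr D}$. This value is taken at a point whose Poincar\'e distance from a base point is $O(\log|\log\ep|)$. By the distance decreasing property of period maps \cite{Scm}, the Hodge norm of $F'$ differs from a fixed norm on $V$ by a factor at most $|\log\ep|^C$. The operators $t^{\pm\nu}$ satisfy a similar bound. Thus
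\[
t^{-\nu}\Psi(w)=\ga F',\qquad\ga:=t^{-\nu}g(w)g(w')^{-1}t^\nu,
\]
where $\ga-1$ has norm $O(\ep^{1/m}|\log\ep|^{C'})$ for the Hodge norm of $F'$. The isometry group of $S$ acts transitively on ${\mathscr D}$. So there is $c'>0$, independent of $F'$, such that $\ga F'\in{\mathscr D}$ whenever this norm is less than $c'$. This proves (b).
\end{proof}

\section{Twisted extensions}\label{S5}
Let $X$ be an irreducible compact variety, and $f:X\to\PP^1$ a non-constant morphism. Let $j:X^\circ\hookrightarrow X$ be the inclusion of $f^{-1}(\C^*)$. Let $\M$ be a Hodge module of weight $w$ with strict support $X$ and polarization $S$. Denote by $\F$ the restriction to $X^\circ$ of its underlying $\C$-complex, endowed with the Hermitian pairing $h:=\eta^wS$.

Let $P^0_k$ and $P^\infty_k$ be the primitive parts of $\Gr^W_{w-1+k}\psi_{f,1}\M$ and $\Gr^W_{w-1+k}\psi_{1/f,1}\M$ for the logarithm $N$ of the monodromy. By the definition of a polarization \cite[5.2.10]{Sa1}, they are polarized by ${}^p\psi S(\,\cdot\,,N^k\,\cdot\,)$.

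Let $\M'$ be the extension of $j^*\M$ which is $j_!$ over $0$ and $j_*$ over $\infty$. The kernel of $j_!j^*\M\to\M$ and the cokernel of $\M\to j_*j^*\M$ are the kernel and the cokernel of $N:\psi_1\M\to\psi_1\M(-1)$. So we have
\begin{equation}
[\M']=[\M]+\sum_{k\geq0}\bigl([P^0_k(k)]+[P^\infty_k(-1)]\bigr).
\label{5.1}
\end{equation}

For $\al\in\R$, let $\K_\al$ be the unitary local system of rank $1$ on $\C^*$ with monodromy $e^{2\pi i\al}$.

\begin{prop}\label{P5.1}
There are signs $\ep_k=\pm1$, depending only on $k$ and $\eta$, with the following property. For all sufficiently small $\al>0$, the complex $j_!(\F\otimes f^*\K_\al)$ is self-dual, and its class in $\Oh(X)$ is
\begin{equation}
\Pol[\M]+\sum_{k\geq0}\ep_k\,\Pol\bigl([P^0_k(k)]+[P^\infty_k(-1)]\bigr).
\label{5.2}
\end{equation}
The sign $\ep_0$ changes if $\eta$ is replaced by $-\eta$.
\end{prop}

\begin{proof}
Let $R:=\C\{\al\}$, where the conjugation fixes the variable $\al$. Let $\K$ be the free $R$-local system of rank $1$ with monodromy $e^{2\pi i\al}$, and put
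\[
\La:=j_!(\F\otimes f^*\K),\qquad\La^\#:=Rj_*(\F\otimes f^*\K).
\]
Their reductions modulo $\al$ are perverse, since $j$ is affine. So they are torsion-free perverse sheaves over $R$, see \cite[Section 3.3]{BBD}. They are dual to each other by $h$. Let $Q$ be the cone of $\La\to\La^\#$.

We first describe $Q$ and its linking pairing, following \cite{Be}, \cite{BB}. The restriction of $Rj_*$ to $f^{-1}(0)$ is the cohomology of a circle with coefficients in the nearby cycles, compatibly with pairings. So the part of $Q$ over $0$ is the cokernel of the injective endomorphism $e^{2\pi i\al}T-1$ of ${}^p\psi_f\F\otimes R$, where $T$ is the monodromy. It is identified with ${}^p\psi_{f,1}\F$, on which $\al$ acts as $-N/2\pi i$. The linking pairing, with coefficients in $R[1/\al]/R$, comes from ${}^p\psi h$ and the cup product on the circle. It is thus given by the usual formula for a mapping torus,
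\[
\pm\,{}^p\psi h\bigl((e^{2\pi i\al}T-1)^{-1}u,\,v\bigr),
\]
where the sign depends only on conventions. Its residue at $\al=0$ is a perfect Hermitian pairing $b$, for which $\al$ is self-adjoint. Hence
\begin{equation}
b=\pm(2\pi i)^{-1}\,{}^p\psi h,\qquad\al=-N/2\pi i\qquad\text{over }\ 0.
\label{5.3}
\end{equation}
Over $\infty$ we must replace $f$ by $1/f$ and $\al$ by $-\al$, so both formulas in \eqref{5.3} change sign. In particular $\La\subset\La^\#$, and $Q=\La^\#/\La$ is killed by a power of $\al$.

We next construct a self-dual lattice. Let $M_\bullet Q$ be the monodromy filtration of $\al$, centered at $0$, and $\La_k\subset\La^\#$ the inverse image of $M_kQ$. The dual of $\La_k$ is $\La_{-k-1}$, and $\al\La_k\subset\La_{k-2}$. Put $R':=\C\{\be\}$ with $\be^2=\al$, and
\[
\La':=\La_{-1}\oplus\be\La_0\subset\La^\#\otimes_RR'.
\]
This is a perverse sheaf over $R'$. It is self-dual, since it corresponds to the subobject $\be\,\Gr^M_0Q$ of $\Gr^M_0Q\otimes_RR'$, which is its own orthogonal complement. Its special fiber is
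\[
\La'/\be\La'=(\La_{-1}/\al\La_0)\oplus\be(\La_0/\La_{-1}).
\]
Since $\al:\Gr^M_1Q\to\Gr^M_{-1}Q$ is bijective, this decomposes further as
\begin{equation}
(\La_{-2}/\al\La_0)\,\oplus\,\al(\La_1/\La_0)\,\oplus\,\be(\La_0/\La_{-1}).
\label{5.4}
\end{equation}
The three summands are orthogonal, by the above description of the duals of the $\La_k$.

We have $\La_{-2}=\La+\al\La_0$, because $\al M_0Q=M_{-2}Q$. So the first summand of \eqref{5.4} is a self-dual quotient of $j_!\F$ extending $\F$. It is therefore $j_{!*}\F$, and its class is $\Pol[\M]$. The other two summands are $\Gr^M_1Q$ with $b(\,\cdot\,,\al\,\cdot\,)$, and $\Gr^M_0Q$ with $b$. By the primitive decomposition, their sum is the orthogonal sum of the primitive parts of the $\Gr^M_kQ$ ($k\geq0$), endowed with $b(\,\cdot\,,\al^k\,\cdot\,)$.

By \eqref{5.3}, the last pairing is $\eta^w\,{}^p\psi S(\,\cdot\,,N^k\,\cdot\,)$ over $0$, up to a constant depending only on $k$. The weight of $P^0_k(k)$ is $w-1-k$. So the ratio of this pairing to the one defining $\Pol[P^0_k(k)]$ in \eqref{1.1} is $c_k\eta^{k+1}$, where $c_k\neq0$ depends only on $k$. The ratio is real, as both pairings are Hermitian. Let $\ep_k$ be its sign. Over $\infty$ there is an additional factor $(-1)^{k+1}$, and
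\[
(-1)^{k+1}\Pol[P^\infty_k(k)]=\Pol[P^\infty_k(-1)].
\]
Thus \eqref{5.2} is the class of $\La'/\be\La'$.

Finally, choose a triangulation for which $\La$ and $\La'$ are constructible, and represent them by bounded complexes of projective cellular sheaves over $R$ and $R'$. The differentials, the pairings, the isometry between them over $R'[1/\be]$, and the necessary homotopies are given by finitely many convergent series. So $\La'$ defines a self-dual complex of families with parameters $\Pi_\si=[0,\be_0]$ for some $\be_0>0$. Its fiber at $\be>0$ is $j_!(\F\otimes f^*\K_{\be^2})$. We conclude by \eqref{2.2}.
\end{proof}

From now on {\it we fix $\eta$ so that $\ep_0=1$}. This specifies the action of $KU^0$ on $\Ot$ used in Theorem~\ref{T2}.

\begin{rem}\label{R5.1}
We will see that $\ep_k=1$ for every $k$, in agreement with the theorem of \cite{DV} that Jantzen forms are polarizations. We deduce this from examples on $\PP^1$, so that no comparison of sign conventions is needed.
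\end{rem}

\section{Proof of Theorem~\ref{T2}}\label{S6}
We may assume that $Y$ is connected, and we argue by induction on $n=\dim Y$. For $n=0$ both sides of \eqref{5} are the Hodge signature. Assume $n\geq1$. Let $r$ be the weight of $\V$, and put
\[
\ga(\V):=\sum_p(-1)^p\,[\Gr_F^p\Vt].
\]
For a locally closed subvariety $Z\subset U$, let $\V_Z$ be the extension by zero to $Y$ of $\V|_Z$.

We will need the counterpart of \eqref{5} for the de Rham complex. By \cite[Section 3.11]{Sa2}, the filtered de Rham complex of $j_!\V$ is quasi-isomorphic to $\Om_Y^\bullet(\log D)\otimes\Vt(-D)$, see also \cite{Sch}. Hence
\begin{equation}
\DR_y[\V_U]=\Bigl(\sum_p(-y)^p\,[\Gr_F^p\Vt]\Bigr)\cdot\DR_y[\R_U].
\label{6.1}
\end{equation}

\smallskip\noindent{\it Step 1: the twist.}
Choose general very ample divisors $H$ and $H'$ such that $D+H$ is linearly equivalent to $H'$, and $D+H+H'$ has simple normal crossings. Let $j':U'\hookrightarrow Y$ be the complement of this divisor. Let $f$ be a rational function with divisor $D+H-H'$, and $X\subset Y\times\PP^1$ the closure of its graph. The projection $\pi:X\to Y$ is an isomorphism outside $B:=(D\cup H)\cap H'$, and $\pi^{-1}(B)=B\times\PP^1$. We apply Section~\ref{S5} to $f:X\to\PP^1$ and $\M:=\IC_X\V$.

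Near a point $b\in B$, there are coordinates $(z_1,\dots,z_{n-1},u)$ such that $f=z_1\cdots z_l/u$. Then $(z_1,\dots,z_{n-1},1/f)$ are coordinates of $X$ near $\{b\}\times(\PP^1\setminus\{0\})$. The local system $\V$ has no monodromy around $u=0$. So the complex underlying $\M$ is there the pullback of a complex on the $z$-polydisk. We have
\[
H^\bullet_c(\C^*,\K_\al)=0\quad(\al\notin\Z),\qquad H^\bullet(\C^*,\Delta^*)=0,
\]
where $\Delta^*$ is a punctured disk around $0$. Hence $\pi_*j_!(\F\otimes f^*\K_\al)$ and $\pi_*\M'$ vanish on $B$. Putting $\V_\al:=\V|_{U'}\otimes f^*\K_\al$, we thus get
\begin{equation}
\begin{aligned}
\pi_*j_!(\F\otimes f^*\K_\al)&=j'_!\V_\al[n],\\
(-1)^n\pi_*[\M']&=[\V_{U\setminus H}]-[\V_{H'\setminus B}(-1)].
\end{aligned}
\label{6.2}
\end{equation}
The first equality respects the pairings, since a pairing on an extension by zero is determined by its restriction to $U'$. By the second, $(-1)^n\pi_*\Pol[\M']$ is equal to
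\[
\Theta(\V):=\Pol\bigl([\V_U]-[\V_{U\cap H}]+[\V_{U\cap H'}]-[\V_{U\cap H\cap H'}]\bigr).
\]

\smallskip\noindent{\it Step 2: the formula up to universal signs.}
A polarization of $\M$ is given on $U'$ by a polarization $S_\V$ of $\V$ multiplied by a sign depending only on $n$, see \cite[Section 5.4.1]{Sa1}. So $h=\eta^rS_\V\otimes q$, with $q$ independent of $\V$. There is a sign $\delta$, depending only on $\eta$ and the convention for polarizations, such that $\delta^r\eta^rS_\V$ polarizes $F$ in the sense of Section~\ref{S4}.

For small $\al>0$, the operators $A$ of $\V_\al$ along $D_k$, $H$ and $H'$ are $A_k+\al$, $\al$ and $1-\al$. Their eigenvalues belong to $(0,1)$. The Deligne extension of $\V_\al$ is then isometric to $\Vt\otimes{\mathscr L}$, where ${\mathscr L}$ is the Deligne extension of $f^*\K_\al$ and has a positive metric. Apply Proposition~\ref{P3.1} to the divisor $D+H+H'$, and put $\kappa':=(-1)^n[{\mathscr L}]\cdot\kappa$. By Propositions~\ref{P4.1} and \ref{P5.1}, together with \eqref{5.1} and \eqref{6.2}, we obtain
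\begin{equation}
\Theta(\V)+e(\V)=\delta^r\,\ga(\V)\cdot\kappa',
\label{6.3}
\end{equation}
where
\[
e(\V):=(-1)^n\sum_{k\geq1}(\ep_k-1)\,\pi_*\Pol\bigl([P^0_k(k)]+[P^\infty_k(-1)]\bigr).
\]
We may use the same $\al$, hence the same $\kappa'$, for $\V$ and for the constant variation $\R$.

\smallskip\noindent{\it Step 3: the signs.}
Take $Y=\PP^1$. Then $e(\R)=0$, so $\kappa'=\Theta(\R)$. For a point $x\in U$ we have $\Pol[\V_x]=\delta^r\ga(\V)\cdot\Pol[\R_x]$, both sides being zero if $r$ is odd. So \eqref{6.3} becomes
\begin{equation}
\Pol[\V_U]+e(\V)=\delta^r\,\ga(\V)\cdot sd[U].
\label{6.4}
\end{equation}
Let $\int$ denote the direct image to a point, and write $\ga=\ga(\V)$. By \eqref{6.1} and the Riemann--Roch theorem, we have the first of the equalities
\[
\textstyle\int\Pol[\V_U]=2\deg\ga-|D|\,\rk\ga,\qquad\int\ga\cdot sd[U]=c\,\deg\ga-|D|\,\rk\ga.
\]
The second holds with $c:=\int[\OO(1)]\cdot sd[\PP^1]$, since $\int sd[\PP^1]=0$.

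Consider first the variation of rank $1$ and weight $0$ on $\C^*$ with monodromy $-1$. Here $e(\V)=0$ and $\deg\ga=1$. So $c=2$.

Let next $\V$ be the $k$th symmetric power ($k\geq1$) of the first cohomology of a Lefschetz pencil of plane cubics. There are $12$ singular fibers, at each of which the monodromy is a single unipotent Jordan block of size $k+1$. Hence $\int e(\V)=\pm12(\ep_k-1)$, and \eqref{6.4} gives
\[
\pm12(\ep_k-1)=(\delta^k-1)(2\deg\ga-12\,\rk\ga).
\]
For $k=1$ the Hodge bundle has degree $1$, so $\rk\ga=0$ and $\deg\ga=-2$. The left-hand side is then $0$ or $\pm24$, and the right-hand side is $0$ or $8$. Therefore $\delta=1$, and then $\ep_k=1$ for every $k$.

\smallskip\noindent{\it Step 4: conclusion.}
The signs do not depend on $Y$. So \eqref{6.3}, applied to $\V$ and to $\R$, gives in general
\[
\Theta(\V)=\ga(\V)\cdot\Theta(\R).
\]
The subvarieties $H$, $H'$ and $H\cap H'$ are transversal to $D$, so the filtered Deligne extension commutes with the restriction to them. By the inductive hypothesis and Lemma~\ref{L2.2}, the last three terms of $\Theta$ cancel on the two sides. What remains is \eqref{5}.\qed

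\section{Proof of Theorem~\ref{T1}}\label{S7}
For a compact variety $X$, let $K^0(X)$ be the Grothendieck ring of algebraic vector bundles, and put
\[
G(X):=\Ot(X)\oplus K_0(X)[y,y^{-1}].
\]
This is a module over $K^0(X)[y,y^{-1}]$, where $y$ acts as $1$ on the first summand. The projection formula holds by Lemma~\ref{L2.2}. The transformation $\phi:=(\Pol,\DR_y)$ commutes with direct images. For a variety $V$ over $X$, we write $\phi[V]$ for $\phi(\Hdg[V\to X])$. Theorem~\ref{T2} and \eqref{6.1} give
\begin{equation}
\phi[\V_U]=\Bigl(\sum_p(-y)^p\,[\Gr_F^p\Vt]\Bigr)\cdot\phi[U]\quad\text{in }\ G(Y).
\label{7.1}
\end{equation}

Let $G_n(X)$ be the $\Z[y,y^{-1}]$-submodule generated by the $\phi[V]$ with $\dim V\leq n$. By Chow's lemma and resolution of singularities, it is generated by those for which $V$ is connected, smooth and projective.

\begin{lem}\label{L7.1}
The submodule $G_n(X)$ is stable by $K^0(X)$.
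\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. By the projection formula it is enough to show $[E]\cdot\phi[Y]\in G_n(Y)$, for a vector bundle $E$ on a connected smooth projective variety $Y$ of dimension $n$. A modification of $Y$ changes $\phi[Y]$ by an element of $G_{n-1}(Y)$. So we may assume that $E$ has a complete flag of subbundles, and then that $E$ is a line bundle. Choose a line bundle $L$ such that $L$ and $E\otimes L$ are very ample. Since $[E](1-[L])^{n+1}=0$, we may further assume that $E$ is very ample.

Embed $Y$ in $\PP^N$ by $E$. Let $Y'\to Y$ be the pullback of the double covering of $\PP^N$ branched along a general quadric. Its branch divisor $D$ is smooth. Let $\V$ be the anti-invariant part of the direct image of the constant sheaf over $U=Y\setminus D$. It has type $(0,0)$, and $\Vt=E^{-1}(D)=E$. So \eqref{7.1} reads
\begin{equation}
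[E]\cdot\bigl(\phi[Y]-\phi[D]\bigr)=\phi[Y']-\phi[Y].
\label{7.2}
\end{equation}
We have $[E]\cdot\phi[D]\in G_{n-1}(Y)$ by induction, and the lemma follows.
\end{proof}

A pure Hodge module with strict support $Z$ is a shifted variation of Hodge structure on a dense open subset $U$ of $Z$. Shrinking $U$, we find a birational morphism $g:Y\to Z$, with $Y$ smooth projective, such that $Y\setminus U$ is a simple normal crossing divisor. By induction on the dimension of the support, the classes $g_*[\V_U]$ of this form generate $K_0(\MHM(X,\R))$. Their images by $\phi$ belong to $G_{\dim X}(X)$ by \eqref{7.1} and Lemma~\ref{L7.1}. This is the assertion of Theorem~\ref{T1}.\qed

\section{Proofs of Corollaries~\ref{C1} and \ref{C2}}\label{S8}
The first assertion of Corollary~\ref{C1} is immediate from Theorem~\ref{T1}.

For the second we return to \eqref{7.2}. The oriented bordism of $\PP^N$ is a free module over the bordism ring, with the linear subspaces as a basis. So the double covering of $\PP^N$ is bordant over $\PP^N$ to $2\,\PP^N+\sum_{k\geq1}M_k\times\PP^{N-k}$, for some closed oriented manifolds $M_k$. Taking the transversal pullback to $Y$, we get
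\[
sd[Y']=2\,sd[Y]+\sum_{k\geq1}\pm\,{\rm sign}(M_k)\,sd[Y\cap\PP^{N-k}]\quad\text{in }\ \Ot(Y),
\]
with general linear subspaces $\PP^{N-k}$. The proof of Lemma~\ref{L7.1} then shows, for every algebraic vector bundle $E$ on $Y$, that
\begin{equation}
[E]\cdot sd[Y]\equiv\rk E\cdot sd[Y]
\label{8.1}
\end{equation}
modulo classes of varieties of smaller dimension.

Let $F_n\subset\Ot(X)$ be generated by the classes of the Hodge modules whose supports have dimension at most $n$. By Theorem~\ref{T2}, Lemma~\ref{L7.1} and \eqref{8.1}, the quotient $F_n/F_{n-1}$ is generated by classes $sd[Y\to X]$, where $Y$ maps birationally onto an $n$-dimensional subvariety $Z$. Such a class is congruent modulo $F_{n-1}$ to $[Z]_{\IC}$ and to $sd[\widetilde Z\to X]$. Corollary~\ref{C1} follows by induction on $n$.

\medskip
We turn to Corollary~\ref{C2}. The difference $[X]_{\IC}-sd[\widetilde X\to X]$ comes from Hodge modules on ${\rm Sing}\,X$. Apply Corollary~\ref{C1} to ${\rm Sing}\,X$, and project to the $(-1)^d$-symmetric summand of $\Ot(X)$. The projection removes the subvarieties of odd codimension, and we get \eqref{3}.

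Consider now the morphisms
\begin{equation}
\Om^{\rm Witt}_{2d}(X)\to H_{2d}\bigl(X,\LL(\Q)\bigr)\to H_{2d}\bigl(X,\LL(\R)\bigr),
\label{8.2}
\end{equation}
where the first is given by intersection complexes, see \cite{Wo}. Since $k_a$ is even, we have $sd[\widetilde Z_a\times\PP^{k_a}]=sd[\widetilde Z_a]$. So \eqref{3} means that
\[
[X]-[\widetilde X]-\sum_am_a[\widetilde Z_a\times\PP^{k_a}]
\]
belongs to the kernel of the composition \eqref{8.2}.

The first morphism comes from a transformation of homology theories. By \cite{Si} it is bijective on the coefficient groups in positive degrees, and injective in the others. By induction on skeleta it is therefore injective in degree $2d$ for any complex of dimension at most $2d$.

The homotopy groups of the fiber of $\LL(\Q)\to\LL(\R)$ are $0$ or $\bigoplus_pW({\mathbb F}_p)$, with $W({\mathbb F}_p)$ the Witt group, and are killed by $4$. This fiber is a $2$-local module over the oriented bordism spectrum, hence a sum of Eilenberg--MacLane spectra, see \cite{TW}. So the kernel of the second morphism is killed by $4$. This proves \eqref{4}.

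For the last assertion, let $X$ be a projective surface with a single singular point, of type $A_2$. The intersection form of $X$ is the orthogonal complement of the negative $A_2$ lattice in a unimodular lattice. Its second residue at $3$ has odd rank, and thus has order $4$ in $W({\mathbb F}_3)=\Z/4\Z$. This residue is a Witt bordism invariant which vanishes for manifolds.\qed

\section{Proof of Proposition~\ref{P1}}\label{S9}
Let $E$ be an Enriques surface with an elliptic pencil whose two double fibers $2C_1$, $2C_2$ have smooth supports. Then $[C_2]-[C_1]$ is a non-zero $2$-torsion element of $H_2(E,\Z)$. Let $T$ be a projective cone, with vertex $v$, over a smooth rational surface with $b_2=3$. Put
\[
X:=(E\times\{0\}\times\{v\})\cup(C_1\times\PP^1\times\{v\})\cup(C_2\times\{0\}\times T)\subset E\times\PP^1\times T.
\]
The stalk of $\IC'_T$ at $v$ is the primitive cohomology of the rational surface, that is, $\R\oplus\R(-1)^2[-2]$. Hence
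\[
\mu:=[\R_{h,X}]-[\IC'_X]=-[\R_{h,C_1}]-[\R_{h,C_2}]-2\,[\R_{h,C_2}(-1)],
\]
and $\Pol(\mu)=sd[C_2]-sd[C_1]$. Its $L$-class is $[C_2]-[C_1]$, which vanishes rationally. On the other hand $E$ is a retract of $X$, and $H_2(E,\LL(\R))=H_2(E,\Z)$ by the Atiyah--Hirzebruch spectral sequence. So $\Pol(\mu)\neq0$ in $\Ot(X)$.

Since the $C_k$ are elliptic curves, we have $\DR_1(\mu)=2[\OO_{C_2}]-2[\OO_{C_1}]$. The class $2[\OO_{C_k}]-[\OO_{2C_k}]$ in $K_0(E)$ is that of a zero-cycle of degree $0$, and it vanishes because ${\rm CH}_0(E)=\Z$. The divisors $2C_1$ and $2C_2$ are linearly equivalent. Therefore $\DR_1(\mu)=0$.\qed

\end{document}
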